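\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Qo}{Q^{\mathrm{ord}}}
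\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\begin{abstract}
Coleman and Mazur asked whether a family of finite slope eigenforms over a punctured disc can acquire infinite slope at the puncture. We answer this question on the characteristic $p$ boundary of the extended eigenvariety of an adjoint group which is compact at infinity and split at an odd prime $p$. For all sufficiently small tame levels, such families exist if and only if the rank is at least $2$. It follows that the halo decomposition of the eigencurve has no analogue over the whole boundary in higher rank.
\end{abstract}

\title[Non-properness of extended eigenvarieties]{Non-properness of extended eigenvarieties and an application to the spectral halo: the split case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

When they constructed the eigencurve, Coleman and Mazur \cite{CM} asked whether a family of overconvergent eigenforms of finite slope, parametrized by a punctured disc, can converge to a form of infinite slope. The absence of such families is known as properness over weight space. Buzzard and Calegari \cite{BC} proved it for $p=2$ and tame level $1$, Calegari \cite{Ca} proved it at integral weights, and Diao and Liu \cite{DL} proved it in general. In higher dimension, Hattori \cite{Ha} treated certain integral weights on Hilbert eigenvarieties, and Zhu \cite{Zh} has recently announced the properness of the cuspidal Hilbert eigenvariety.

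Following an idea of Coleman, eigenvarieties have been enlarged to adic spaces with a boundary in characteristic $p$. This is due to Andreatta, Iovita and Pilloni \cite{AIP}, and for more general groups to Johansson and Newton \cite{JN} and to Gulotta \cite{Gu}. The known results on the geometry near the boundary point towards properness. For definite quaternion algebras over $\Q$, Liu, Wan and Xiao \cite{LWX} showed that the eigencurve breaks up there into pieces which are finite over weight space. Ren and Zhao \cite{RZ} proved a version of this for Hilbert modular forms, when $p$ splits completely and every coordinate of the weight is near the boundary. See also \cite{JN2} for the Hilbert case, and \cite{Ye} for slope bounds on definite unitary groups.

In this work we consider the question of Coleman and Mazur on the boundary itself, and show that properness fails in every rank greater than one. Let $p$ be an odd prime. Let $G$ be a non-trivial adjoint semisimple group over $\Q$ such that $G(\mathbb{R})$ is compact and $G_{\Q_p}$ is split. Let $\cE\to\cW$ be the extended eigenvariety of \cite{JN}, of tame level $K^p$. Fix a complete algebraically closed non-archimedean field $C$ of characteristic $p$. We write $D$ for a closed disc over $C$ centred at $0$, and $D^*=D-\{0\}$.

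\begin{defn}
We say that $\cE$ is \emph{proper along the boundary} if a morphism $D^*\to\cE$ extends to $D$ whenever its composite with $\cE\to\cW$ does.
\end{defn}

\begin{thm}\label{thm:intro}
For every sufficiently small $K^p$, the eigenvariety $\cE$ is proper along the boundary if and only if $G$ has rank $1$.
\end{thm}

This applies to totally definite quaternion algebras over any totally real field $F\neq\Q$ in which $p$ splits completely, provided that the algebra is split above $p$. It also applies to the definite unitary, orthogonal, symplectic and exceptional groups which are split at $p$. We work with adjoint groups in order to exclude the examples one could obtain by twisting by a family of characters.

\begin{cor}\label{cor:halo}
Assume that $G$ has rank at least $2$ and that $K^p$ is sufficiently small. Then there is a characteristic $p$ point of $\cW$ having no open neighbourhood over which $\cE$ is a disjoint union of finite covers.
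\end{cor}

To explain the proof, we recall what happens in rank one. There the weight has a single coordinate $w$, and by \cite{LWX} the valuations of the $U_p$-eigenvalues in characteristic $p$ are fixed multiples of $v(w)$. The non-ordinary eigenvalues therefore tend to $0$ with $w$. This does not contradict properness, because the point $p=w=0$ is not analytic and has been removed from $\cW$. In higher rank, let $w$ be the coordinate attached to a simple coroot $\alpha^\vee$. The locus $p=w=0$ now contains analytic points, and we place the puncture at one of them.

There are three steps. First, Hida's projector for the simple roots other than $\alpha$ cuts out a factor of the Fredholm series modulo $p$ which is governed by a Levi subgroup of semisimple rank one. This is done in \S\ref{sec:ord}. Second, we show in \S\ref{sec:series} that the coefficients of this factor vanish to superlinear order along $w=0$, and that infinitely many of them are non-zero, whatever the other coordinates of the weight may be. Both the estimate and the Atkin--Lehner argument used in this step are those of \cite{LWX}, which we adapt to ordinary parts. Third, we construct punctured discs in the spectral variety and lift them to $\cE$, in \S\ref{sec:discs}.

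\begin{rem}
Our results concern discs in characteristic $p$ only, and are compatible with the properness theorems quoted above. We do not decide the question in characteristic $0$, or for groups which are not split at $p$. Nor do we determine the full set of boundary weights at which properness fails.
\end{rem}

\subsection{Notation}\label{ss:notation}
Fix a split model of $G$ over $\Z_p$, a Borel subgroup $TN$ with $T$ a split torus, and the opposite unipotent subgroup $\Nb$. For a subgroup scheme $H$, put $H_0=H(\Z_p)$, and for $m\geq1$ let $H_m\subset H_0$ be the kernel of reduction modulo $p^m$. The Iwahori subgroup is $I=\Nb_1T_0N_0$, and its pro-$p$ radical is $I(1)=\Nb_1T_1N_0$. We set
\[
A=\Z_p[[T_1]],\qquad \cW=\Spa(\Z_p[[T_0]])^{\mathrm{an}}.
\]
A $C$-point of $\cW$ is a product $\kappa\omega$, where $\kappa\colon T_1\to C^\times$ is a \emph{non-trivial} continuous character and $\omega$ is a character of $T(\F_p)$.

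For a simple root $\beta$, let $z_\beta\in T(\Q_p)$ be the value at $p$ of the corresponding fundamental coweight. Put
\[
Y=G(\Q)\backslash G(\mathbb{A}_f)/K^p .
\]
This is a profinite set with a right action of $G(\Q_p)$. From now on we assume that
\begin{itemize}
\item[(a)] $G_0$ acts freely on $Y$;
\item[(b)] the Steinberg representation of $G(\Q_p)$ occurs in $C^\infty(Y,\mathbb{C})$.
\end{itemize}
Both conditions persist when $K^p$ is made smaller. The first holds for neat $K^p$. The second holds for some $K^p$, because a discrete series representation of $G(\Q_p)$ is a local component of an automorphic representation \cite{Cl}.

\section{Preliminaries on the extended eigenvariety}

\subsection{Hecke operators}
Let $M=\Z_p[[Y/N_0]]$, an $A$-module through right translation. If $z\in T(\Q_p)$ satisfies $zN_0z^{-1}\subset N_0$, define a continuous $A$-linear operator on $M$ by
\[
U_z[y]=\sum_{n\in N_0/zN_0z^{-1}}[ynz].
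\]
We have $U_zU_{z'}=U_{zz'}$. Put $U_\beta=U_{z_\beta}$ and $U=\prod_\beta U_\beta$.

Let $y_1,\dots,y_h$ represent $Y/I(1)$, and let $n_1,\dots,n_d$ be an ordered basis of the uniform pro-$p$ group $\Nb_1$. For $a\in\Z_{\geq0}^d$ put $x^a=\prod_j([n_j]-1)^{a_j}$. By condition (a),
\begin{equation}\label{eq:basis}
M=\prod_{i,a}A\cdot y_ix^a .
\end{equation}

\subsection{The construction of Johansson and Newton}\label{ss:JN}
For a non-trivial continuous character $\kappa\colon T_1\to C^\times$ and $\rho<1$, let $M^\rho_\kappa$ be the Banach space of sums $\sum c_{i,a}y_ix^a$ with $c_{i,a}\in C$ and $|c_{i,a}|\rho^{|a|}\to0$. This is the direct sum, over all $\omega$, of the spaces of distribution-valued forms of weight $\kappa\omega$ and radius $\rho$. The identification sends a form $\phi$ to $\sum_i y_i\phi(y_i)$, and there is no cohomology in positive degree. We use the following facts from \cite[\S\S3--4]{JN}.
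\begin{enumerate}
\item For $\rho$ close to $1$, the operators $U_\beta$ and the Hecke operators away from $p$ act on $M^\rho_\kappa$ with norm at most $1$, and $U$ is compact.
\item There is a Fredholm series $F$ over $\cW$ such that
\[
\det(1-XU\mid M^\rho_\kappa)=\prod_\omega F(\kappa\omega,X).
\]
\item Let $\cZ\subset\cW\times\mathbb{A}^1$ be the zero locus of $F$. There is a finite surjective morphism $\cE\to\cZ$, and the Hecke operators generate $\cO_\cE$ over $\cO_\cZ$. Their values at points of $\cE$ have absolute value at most $1$, and $U=X^{-1}$ is invertible on $\cE$.
\end{enumerate}

\subsection{Fredholm series modulo $p$}
For an infinite matrix $V$, we write
\[
\operatorname{Char}(V)=\sum_{n\geq0}(-X)^n\sum_{|S|=n}\det(V_{S,S})
\]
for the generating series of its principal minors, when the inner sums converge. For a compact operator written in an orthogonal basis, this is the Fredholm determinant \cite{Se}. In characteristic $p$ it can be computed at finite level.

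Let $\ga\subset A$ be an open ideal containing $p$. For $m\geq1$ so large that $T_m\subset1+\ga$, let $\cF_m$ be the kernel of
\[
M/\ga M\longrightarrow M_{\ga,m}:=\Z_p[Y/G_mN_0]\otimes_AA/\ga .
\]

\begin{lemma}\label{lem:finite}
We have $U_\beta\cF_m\subset\cF_m$ and $U\cF_m\subset\cF_{m+1}$. Let $V$ be a continuous $A$-linear operator on $M$ such that $V\cF_j\subset\cF_{j+1}$ for all $j\geq m$. Then only finitely many principal minors of $V$ in the basis \eqref{eq:basis} are non-zero modulo $\ga$, and
\[
\operatorname{Char}(V)\equiv\det(1-XV\mid M_{\ga,m})\pmod{\ga}.
\]
\end{lemma}

\begin{proof}
Let $z=\prod_\beta z_\beta$, $K=G_mN_0=N_0T_m\Nb_m$ and $K'=N_0T_m\Nb_{m+1}$. Since $z^{-1}\Nb_mz\subset\Nb_{m+1}$, we have
\begin{equation}\label{eq:cosets}
KzK'=\coprod_{n\in N_0/zN_0z^{-1}}nzK'.
\end{equation}
So the transpose of $U$ sends $K'$-invariant functions on $Y$ to $K$-invariant functions. As $T_m$ acts trivially modulo $\ga$, this gives $U\cF_m\subset\cF_{m+1}$. The same argument with $z=z_\beta$ and $K'=K$ applies to $U_\beta$.

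In characteristic $p$ we have $([n_j]-1)^{p^{m-1}}=[n_j^{p^{m-1}}]-1$. Hence $\cF_m$ contains every $y_ix^a$ with $\max_ja_j\geq p^{m-1}$. By counting ranks, it is the closed span of these vectors. Suppose that a finite set $S$ of basis vectors meets $\cF_m$, and take the largest $j$ such that $S$ meets $\cF_j$. The column of $V_{S,S}$ indexed by an element of $S\cap\cF_j$ vanishes modulo $\ga$. The remaining sets $S$ give the principal minors of $V$ on $M_{\ga,m}$.
\end{proof}

In particular, $\operatorname{Char}(U)$ is a well-defined element of $(A/p)[[X]]$. Its specialization at a non-trivial $\kappa$ is $\prod_\omega F(\kappa\omega,X)$.

\section{Statement of the main result}

Fix a simple root $\alpha$, and let $Z=\ker\alpha\subset T$. Since $G$ is adjoint, $Z$ is a split torus. Since $p$ is odd, $T_1=Z_1\times\alpha^\vee(1+p\Z_p)$. For $x\in1+p\Z_p$ put $\chi(x)=[\alpha^\vee(x)]\in A^\times$. Then
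\[
A=R[[w]],\qquad\text{where }R=\Z_p[[Z_1]]\text{ and }w=\chi(\exp p)-1.
\]
The group $Z_1$ has non-trivial continuous characters with values in $C^\times$ exactly when the rank of $G$ is at least $2$.

\begin{thm}\label{thm:main}
Let $\kappa_0\colon Z_1\to C^\times$ be a non-trivial continuous character. For an unbounded set of rational numbers $\sigma>0$, there is a morphism $f\colon D^*\to\cE$ with the following properties.
\begin{enumerate}
\item The weight of $f$ extends to a morphism $D\to\cW$ whose restriction to $Z_1$ is the constant character $\kappa_0$. The function $w$ on $D$ vanishes at $0$ and nowhere else.
\item All Hecke eigenvalues extend to analytic functions on $D$, and
\[
\ord_0(f^*U)=\sigma\cdot\ord_0(w).
\]
\end{enumerate}
In particular, $f$ does not extend to $D$.
\end{thm}

The proof occupies \S\S\ref{sec:ord}--\ref{sec:discs}, where we assume that $G$ has rank at least $2$.

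\section{Ordinary parts}\label{sec:ord}

The material up to Proposition \ref{prop:free} is standard Hida theory, in the form given by Emerton \cite{Em}. We include the proofs.

\subsection{The projector}
Let $L\supset T$ be the Levi subgroup with roots $\pm\alpha$; its centre is $Z$. Put $N_L=N\cap L$ and $\Nb_L=\Nb\cap L$. Let $N'$ and $\Nb'$ be the unipotent radicals of $LN$ and $L\Nb$. We set
\[
z'=\prod_{\beta\neq\alpha}z_\beta\in Z(\Q_p),\qquad J=\Nb_{L,1}T_1N_{L,0},\qquad Q=\Z_p[[Y/N'_0]].
\]
The monoid $L^+=\{l\in L(\Q_p):lN'_0l^{-1}\subset N'_0\}$ contains $L_0$, $z_\alpha$ and $z'$. It acts on $Q$ on the right by
\[
[y]\cdot l=\sum_{n\in N'_0/lN'_0l^{-1}}[ynl].
\]
Let $U'$ denote the action of $z'$. The module of $N_{L,0}$-coinvariants of $Q$ is $M$, and on it we have $U=U_\alpha U'$.

For an open subgroup $H\subset J$ containing $L_m$, and for $j\geq m$, put
\[
K_j(H)=G_jHN'_0=N'_0H\Nb'_j .
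\]
We have $z'^{-1}\Nb'_jz'\subset\Nb'_{j+1}$, and $z'$ centralizes $H$. Arguing as for \eqref{eq:cosets}, we find that $U'$ maps the kernel of $Q\to\Z_p[Y/K_j(H)]$ into the kernel of $Q\to\Z_p[Y/K_{j+1}(H)]$. So $Q$ is an inverse limit of finite quotients on which $U'$ acts, and
\[
e=\lim_{n\to\infty}U'^{\,n!}
\]
is a continuous idempotent commuting with $L^+$. The same property shows that $e$ kills the kernel of $Q_H\to\Z_p[Y/K_m(H)]$. Writing $\Qo=eQ$, we obtain
\begin{equation}\label{eq:control}
(\Qo)_H\cong e\,\Z_p[Y/K_m(H)].
\end{equation}

\begin{prop}\label{prop:free}
The action of $L^+$ on $\Qo$ extends to $L(\Q_p)$, and $\Qo$ is free of finite rank $r\geq1$ over $\Z_p[[J]]$.
\end{prop}

\begin{proof}
The element $z'$ acts invertibly on $\Qo$, and every $l\in L(\Q_p)$ satisfies $lz'^k\in L^+$ for large $k$. This proves the first assertion.

Since $I(1)=\Nb'_1JN'_0$ acts freely on $Y$, the module $Q$ is a product of copies of the local ring $\Z_p[[J]]$. So its summand $\Qo$ is a projective profinite module. By \eqref{eq:control} with $H=J$ and $m=1$, the reduction of $\Qo$ modulo the maximal ideal is $e\,\F_p[Y/I(1)]$. Hence $\Qo$ is free, of rank equal to the dimension $r$ of this space. Finally, the standard basis elements of the Iwahori--Hecke algebra act by roots of unity on the line of $I$-invariants in the Steinberg representation. By condition (b), $U'$ has a unit eigenvalue at level $I(1)$, so $r\geq1$.
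\end{proof}

\subsection{A model of rank one}\label{ss:model}
We have $J=Z_1\times J'$, where $J'=\Nb_{L,1}\,\alpha^\vee(1+p\Z_p)\,N_{L,0}$. Put $t=z_\alpha^{-1}$. Choose an isomorphism $L/Z\cong\PGL_2$ over $\Q_p$ under which
\[
t=\mat{p}{0}{0}{1},\qquad \Nb_{L,1}=\mat{1}{\Z_p}{0}{1},\qquad N_{L,0}=\mat{1}{0}{p\Z_p}{1}.
\]
Then $J'$ maps isomorphically onto the image of the group of integral matrices congruent to $\mat{1}{*}{0}{1}$ modulo $p$. We write $u^+(b)$ and $u^-(c)$ for the unipotent elements of $L(\Q_p)$ which map to $\mat{1}{b}{0}{1}$ and $\mat{1}{0}{c}{1}$.

Let $\cD=\Z_p[[J/N_{L,0}]]$. Using $u^+$, we identify it with the module of $A$-valued measures on $\Z_p$, that is, with $A[[x]]$ for $x=[1]-[0]$. An element $\gamma=\mat{a}{b}{c}{d}$ of $J'$, normalized so that $d\in1+p\Z_p$, acts on Dirac measures by
\begin{equation}\label{eq:action}
\gamma[s]=\chi(cs+d)\,\chi(\det{}^\circ\gamma)^{-1/2}\left[\frac{as+b}{cs+d}\right].
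\end{equation}
Here $\det^\circ\gamma\in1+p\Z_p$ is the unit part of the determinant. The same formula defines an action of the monoid generated by $J'$ and $t$. Put $\delta_j=t\,u^-(pj)$, so that $J'tJ'=\coprod_{j=0}^{p-1}J'\delta_j$. Then
\begin{equation}\label{eq:U}
eM=\Qo\otimes_{\Z_p[[J]]}\cD,\qquad U_\alpha(q\otimes\mu)=\sum_{j=0}^{p-1}q\delta_j^{-1}\otimes\delta_j\mu .
\end{equation}
Indeed, the coset decomposition shows that the sum is well defined on the tensor product. It agrees with the definition of $U_\alpha$ when $\mu=[0]$, and $[0]$ generates $\cD$ over $\Z_p[[J]]$.

A basis $q_1,\dots,q_r$ of $\Qo$ identifies $eM$ with $\cD^r$. Expanding the elements $(U'q_i)\delta_j^{-1}$ in this basis, we see that $U$ acts on $\cD^r$ by an $r\times r$ matrix of operators of the form
\begin{equation}\label{eq:blocks}
\sum_j\theta_j\delta_j,\qquad\theta_j\in\Z_p[[J]]=R[[J']].
\end{equation}

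\section{The Fredholm series of the ordinary part}\label{sec:series}

We quote the following estimate from \cite[Proposition 3.14]{LWX}. It is stated there for the Mahler basis, which is dual to the basis $(x^m)$. The scalar $\chi(\det^\circ\gamma)^{-1/2}$ in \eqref{eq:action} does not affect it.

\begin{lemma}[Liu--Wan--Xiao]\label{lem:LWX}
For $\gamma\in J'tJ'$, the coefficient of $x^n$ in $\gamma x^m$ lies in $(p,w)^{\max(m-\lfloor n/p\rfloor,\,0)}$.
\end{lemma}

Ideals of $A$ are closed, so the same estimate holds for the operators \eqref{eq:blocks}. Define
\[
\lambda(n)=\sum_{j=0}^{n-1}\bigl(\lfloor j/r\rfloor-\lfloor j/pr\rfloor\bigr).
\]
This function is convex, and $\lambda(n)/n\to\infty$. Write $U$ on $\cD^r$ in the basis $(q_ix^m)$. The principal minor indexed by distinct pairs $(i_1,m_1),\dots,(i_n,m_n)$ lies in $(p,w)^k$, where
\[
k=\sum_j\bigl(m_j-\lfloor m_j/p\rfloor\bigr)\geq\lambda(n).
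\]
We therefore obtain a series
\[
P(X)=\operatorname{Char}(U\mid\cD^r)=\sum_{n\geq0}c_nX^n,\qquad c_n\in(p,w)^{\lambda(n)}\subset A .
\]
Note that the maximal ideal of $R$ plays no role in this estimate.

\begin{prop}\label{prop:factor}
For every non-trivial continuous $\kappa\colon T_1\to C^\times$, the series $P(\kappa,X)$ divides $\prod_\omega F(\kappa\omega,X)$ in the ring of entire series over $C$.
\end{prop}

\begin{proof}
The idempotent $e$ preserves each $\cF_m$, so Lemma \ref{lem:finite} applies to $eU$ and to $(1-e)U$. It gives
\[
\operatorname{Char}(U)=\operatorname{Char}(eU)\operatorname{Char}((1-e)U)\quad\text{in }(A/p)[[X]].
\]
Take $H=L_mN_{L,0}$ in \eqref{eq:control}. Then $K_m(H)=G_mN_0$, and we obtain a $U$-equivariant isomorphism
\[
eM_{\ga,m}\cong\bigl(\cD/(\ga,x^{p^{m-1}})\bigr)^r .
\]
For large $m$, the principal minors on $\cD^r$ which involve an exponent at least $p^{m-1}$ lie in $\ga$. Hence $\operatorname{Char}(eU)=P$ in $(A/p)[[X]]$.

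It remains to see that $\operatorname{Char}((1-e)U)$ is entire at $\kappa$. The matrix coefficients of $e$ lie in $A$, and are limits of those of the operators $U'^{\,n!}$, which have norm at most $1$ on $M_\kappa^\rho$. So $e$ defines a bounded operator on $M^\rho_\kappa$. Therefore $(1-e)U$ is compact, and its Fredholm determinant is entire.
\end{proof}

\begin{prop}\label{prop:touch}
For infinitely many $n$, the image of $c_n$ in $A/p$ is a unit multiple of $w^{\lambda(n)}$.
\end{prop}

The proof passes through characteristic $0$. Let $E=\Q_p(\mu_p)$, with $v(p)=1$. For $k\geq0$ and a character $\epsilon$ of $1+p\Z_p$ of order $p$, let $\nu_{k,\epsilon}\colon A\to E$ be trivial on $Z_1$ and send $\chi(x)$ to $x^{2k}\epsilon(x)$. The image of $w$ has valuation $1/(p-1)<1$. Put $n_k=rp(2k+1)$. A direct summation gives
\[
\frac{\lambda(n_k)}{p-1}=\frac{(2k+1)n_k}{2}.
\]

\begin{lemma}\label{lem:AL}
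For each $k$, there is an $\epsilon$ such that $P(\nu_{k,\epsilon},X)$ has $n_k$ reciprocal roots, counted with multiplicity, whose valuations have sum at most $(2k+1)n_k/2$.
\end{lemma}

We first deduce the Proposition from the Lemma.

\begin{proof}[Proof of Proposition \ref{prop:touch}]
The Newton polygon of $P(\nu_{k,\epsilon},X)$ lies on or above the convex polygon through the points $(n,\lambda(n)/(p-1))$. For $\epsilon$ as in Lemma \ref{lem:AL}, the two meet at $n=n_k$. If $n_k$ is interior to a side of the Newton polygon, then by convexity they agree along that whole side. In either case they meet at a vertex $n\geq n_k$ of the Newton polygon, and there
\[
v(\nu_{k,\epsilon}(c_n))=\lambda(n)/(p-1).
\]
Write $c_n=\sum_ib_ip^iw^{\lambda(n)-i}$ with $b_i\in A$. Under $\nu_{k,\epsilon}$, the terms with $i>0$ have strictly larger valuation. So $\nu_{k,\epsilon}(b_0)$ is a unit, and hence $b_0$ is a unit of the local ring $A$. Now let $k$ tend to infinity.
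\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:AL}]
We specialize along $\nu_{k,\epsilon}$. For $|w|\leq\rho<1$, let $\cD^\rho$ be the Banach space of series $\sum a_mx^m$ over $E$ with $|a_m|\rho^m\to0$. By Lemma \ref{lem:LWX}, the rows of the matrix of $U$ on $(\cD^\rho)^r$ indexed by $x^n$ have norm at most $\rho^{n-\lfloor n/p\rfloor}$. So $U$ is compact, with Fredholm determinant $P(\nu_{k,\epsilon},X)$.

Let $\cL$ be the space of functions $\Z_p\to E$ which are polynomial of degree at most $2k$ on each class modulo $p$. It is stable under the transpose of \eqref{eq:action}, since $\epsilon(cs+d)$ depends only on $s$ modulo $p$. The Mahler coefficients of a locally analytic function decay exponentially, so $\cL^\vee$ is a continuous quotient of $\cD^\rho$ when $\rho$ is close to $1$. Writing $Q_0=(\Qo)_{Z_1}$, we get a $U$-equivariant quotient
\[
V_\epsilon=Q_0\otimes_{\Z_p[[J']]}\cL^\vee
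\]
of $(\cD^\rho)^r$, of dimension $n_k$. Thus $\det(1-XU\mid V_\epsilon)$ divides $P(\nu_{k,\epsilon},X)$.

An element of $Z(\Q_p)$ acts on $Q_0$ by a $\Z_p[[J']]$-linear automorphism. It therefore stabilizes a lattice in $V_\epsilon$ and has unit determinant. This applies in particular to $U'$. So it suffices to prove that
\begin{equation}\label{eq:AL}
v(\det(U_\alpha\mid V_\epsilon))+v(\det(U_\alpha\mid V_{\epsilon^{-1}}))=(2k+1)n_k .
\end{equation}

Let $\Gamma\subset J'$ be the subgroup defined by $b\equiv0\bmod p$, which is the stabilizer of the class $p\Z_p$. The representation $\cL^\vee$ of $J'$ is induced from its summand supported on $p\Z_p$. As a representation of $\Gamma$, this summand is $W\otimes\psi$. Here $W$ is the algebraic representation of $\PGL_2$ dual to the polynomials of degree at most $2k$, and $\psi(\gamma)=\epsilon(d/a)^{1/2}$. Each $\delta_j$ preserves the summand and acts on it as $p^k$ times its algebraic action on $W$.

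Let $L(\Q_p)$ act on $\Pi=Q_0\otimes_{\Z_p}W$ by $l(q\otimes\mu)=ql^{-1}\otimes l\mu$. Then $V_\epsilon$ is the quotient of $\Pi$ by the relations $\gamma\xi=\psi(\gamma)^{-1}\xi$ for $\gamma\in\Gamma$. By \eqref{eq:U}, the operator $U_\alpha$ on $V_\epsilon$ is induced by $p^k\sum_jt\,u^-(pj)$.

Choose $\iota\in L(\Q_p)$ lifting $\mat{0}{1}{1}{0}$. It normalizes $\Gamma$ and inverts $\psi$, so it induces an isomorphism $V_{\epsilon^{-1}}\to V_\epsilon$. We have $\iota t\iota^{-1}=\zeta t^{-1}$ for some $\zeta\in Z(\Q_p)$. Therefore $\iota U_\alpha\iota^{-1}U_\alpha$ is induced on $V_\epsilon$ by
\[
p^{2k}\zeta\sum_{i,j=0}^{p-1}t^{-1}u^+(pi)\,t\,u^-(pj)=p^{2k}\zeta\sum_{i,j=0}^{p-1}\gamma_{ij}\,u^+(i),
\]
where
\[
\gamma_{ij}=u^+(i)u^-(pj)u^+(-i)=\begin{pmatrix}1+pij&-pi^2j\\ pj&1-pij\end{pmatrix}\in\Gamma .
\]
Now $\psi(\gamma_{ij})=\epsilon(1-pij)$. So $\sum_j\psi(\gamma_{ij})^{-1}$ equals $p$ for $i=0$ and vanishes otherwise. Hence $\iota U_\alpha\iota^{-1}U_\alpha=p^{2k+1}\zeta$ on $V_\epsilon$. Taking determinants gives \eqref{eq:AL}.
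\end{proof}

\section{Construction of the punctured discs}\label{sec:discs}

We will use the following observation twice. Let $\Phi(u,y)$ be analytic near $(0,y_0)\in C^2$, with $\Phi(0,y_0)=0$ and $\Phi(0,y)$ not identically zero. The normalization of the reduced curve $\Phi=0$ is smooth, so each of its $C$-points has a neighbourhood which is a disc. Hence there are analytic functions $u(\tau),y(\tau)$ on a disc $D$ such that $\Phi(u(\tau),y(\tau))=0$, $y(0)=y_0$, and $u$ vanishes exactly at $\tau=0$. We call such a pair a \emph{branch} through $(0,y_0)$.

\begin{prop}\label{prop:spectral}
Theorem \ref{thm:main} holds with $\cZ$ in place of $\cE$, the only Hecke eigenvalue considered being $U=X^{-1}$.
\end{prop}

\begin{proof}
Specialize $R$ along $\kappa_0$. Then $c_n$ becomes an element of $\cO_C[[w]]$, of order $o_n\geq\lambda(n)$ at $w=0$. By Proposition \ref{prop:touch}, infinitely many $o_n$ are finite. Since $\lambda(n)/n\to\infty$, the lower convex hull of the points $(n,o_n)$ has infinitely many sides, each of finite length, and their slopes tend to infinity.

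Take a side of slope $\sigma>0$, lying on the line $o=\sigma n+\eta$. Choose $\ell\geq1$ with $\ell\sigma,\ell\eta\in\Z$, and put
\[
\Phi(u,y)=\sum_{n\geq0}u^{-\ell(\sigma n+\eta)}c_n(u^\ell)\,y^n .
\]
The coefficient of $y^n$ lies in $u^{\ell(o_n-\sigma n-\eta)}\cO_C[[u]]$. These exponents are non-negative and grow superlinearly, so $\Phi$ is analytic on $\{|u|<1\}\times\mathbb{A}^1$. The polynomial $\Phi(0,y)$ has at least two non-zero terms, coming from the ends of the side. So it has a root $y_0\neq0$.

Take a branch through $(0,y_0)$, and shrink $D$ so that $y(\tau)$ has no zero. Let $\kappa_\tau$ be the character of $T_1$ which equals $\kappa_0$ on $Z_1$ and has $w=u(\tau)^\ell$. It is non-trivial for every $\tau$, \emph{including} $\tau=0$. So for each $\omega$, the rule $\tau\mapsto\kappa_\tau\omega$ defines a morphism $D\to\cW$. On $D^*$, put
\[
X(\tau)=u(\tau)^{-\ell\sigma}y(\tau).
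\]
Then $P(\kappa_\tau,X(\tau))=0$. By Proposition \ref{prop:factor}, the product $\prod_\omega F(\kappa_\tau\omega,X(\tau))$ vanishes on $D^*$. Since $\cO(D^*)$ is a domain, one of its factors vanishes. This gives the morphism $D^*\to\cZ$, and $X^{-1}=u^{\ell\sigma}/y$ has order $\sigma\cdot\ord_0(w)$ at $0$.
\end{proof}

A finite cover of a punctured disc in characteristic $p$ need not extend across the puncture. To lift our family to $\cE$ we therefore use the integrality of the Hecke eigenvalues.

\begin{lemma}\label{lem:lift}
Let $g\colon D^*\to\cZ$ be a morphism. There is a morphism of discs $\phi\colon D'\to D$ with $\phi^{-1}(0)=\{0\}$ such that $g\circ\phi\colon D'^*\to\cZ$ lifts to $\cE$.
\end{lemma}

\begin{proof}
By \S\ref{ss:JN}(3), $g^*\cO_\cE$ is a coherent algebra with support $D^*$, generated by the Hecke operators. Dividing by its torsion, we get a quotient algebra $\mathcal{B}$ which is locally free of some rank $b\geq1$. We prove by induction on $b$ that the Lemma holds whenever there is such a quotient. If $b=1$, then $\mathcal{B}=\cO_{D^*}$, which gives the lift.

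Suppose that $b>1$. Then some Hecke operator $\theta$ is not a scalar in $\mathcal{B}$. Its eigenvalues on the fibres of $\mathcal{B}$ have absolute value at most $1$. So the coefficients of its characteristic polynomial are bounded functions on $D^*$, and they extend to $D$. After pulling back along a branch, we may assume that this polynomial has a root $\theta_0\in\cO(D)$. The operator $\theta$ is still not a scalar, because the locus where it is scalar is discrete. Multiplication by $\theta-\theta_0$ on $\mathcal{B}$ is thus non-zero, and has determinant zero. Hence $\mathcal{B}/(\theta-\theta_0)$, modulo torsion, is locally free of rank strictly between $0$ and $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:lift} to the morphism of Proposition \ref{prop:spectral}. Composition with $\phi$ multiplies the orders of $w$ and of $U$ by the same positive integer. The Hecke eigenvalues are bounded on the punctured disc, so they extend across $0$. Finally, $U$ is invertible on $\cE$ while $f^*U$ vanishes at $0$, so $f$ does not extend.
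\end{proof}

\section{Properness and the spectral halo}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
If the rank is at least $2$, Theorem \ref{thm:main} shows that $\cE$ is not proper along the boundary.

Assume that the rank is $1$. The characteristic $p$ locus of $\cW$ is then a finite union of copies of $\Spa\F_p((w))$. The fibre of $\cE$ over each of them is a disjoint union of spectra of finite local $\F_p((w))$-algebras. Since $D^*$ is connected and reduced, a morphism $D^*\to\cE$ factors through $\Spa k$ for a finite extension $k$ of $\F_p((w))$. The homomorphism $\cO_k\to\cO(D^*)$ takes values in bounded functions, so it factors through $\cO(D)$. If the weight extends to $D$, then $w$ is a unit on $D$. We obtain a continuous homomorphism $k=\cO_k[1/w]\to\cO(D)$, which is the required extension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:halo}]
Take $f$ as in Theorem \ref{thm:main}, and consider the image of $0\in D$ in $\cW$. Suppose that $\cE$ is a disjoint union of finite covers over a neighbourhood of this point. We may take the neighbourhood to be affinoid, and shrink $D$ so that it maps into it. Since $D^*$ is connected, $f$ lands in one of the covers, which is affinoid. The function $U^{-1}$ is then bounded along $f$, contrary to Theorem \ref{thm:main}(2).
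\end{proof}

\end{document}
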